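# The successive minima of Jacobians of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants, how large each successive minimum of the period lattice of a Jacobian of genus $g$ can be. Buser and Sarnak showed that the largest squared first minimum has order $\log g$. We show that the largest squared $g$-th minimum has order $g^{1/3}$, and we find the order of every minimum in between. The remaining minima are unbounded. This answers a question of Balacheff, Parlier and Sabourau.

## 1. Introduction

Let $S$ be a compact Riemann surface of genus $g\ge2$. The real harmonic 1-forms with integer periods form a lattice $\Lambda(S)$ of rank $2g$. With the energy $E(\omega)=\int_S\omega\wedge\star\omega$ as squared norm, it is isometric to the period lattice of the Jacobian.

Buser, Makover, Muetzel and Silhol [BMMS] describe this lattice when one geodesic is pinched. Their work belongs to the geometric approach to the Schottky problem begun by Buser and Sarnak [BS], which asks what shapes these lattices can have. We answer this question for each successive minimum.

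Let $m_j(S)$ be the least $M$ such that $\Lambda(S)$ contains $j$ linearly independent forms of energy at most $M$. Thus $m_j$ is the square of the $j$-th successive minimum. Put
$$\mathsf M_j(g)=\sup\{m_j(S): S\text{ has genus }g\}.$$
Throughout, $c$ and $C$ denote positive absolute constants that may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$.

### Previous results

- Buser and Sarnak [BS] proved $\mathsf M_1(g)\asymp\log g$. They also showed that there are principally polarized abelian varieties with $m_1\ge cg$.
- Muetzel [Mu] proved $\mathsf M_2(g)\le3.1\log(8g-7)$.
- Balacheff, Parlier and Sabourau [BPS] proved $\mathsf M_j(g)\le\frac{C}{1-\lambda}\log(g+1)$ for $j\le\lambda g$, $\lambda<1$. They left open whether this is sharp in the number of vectors of energy $O(\log g)$.
- For $j>g$ one has $\mathsf M_j(g)=\infty$, by pinching $g$ disjoint, homologically independent curves.

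For the last finite value, the best bounds I know of were $c\log g\le\mathsf M_g(g)\le2g$. The upper bound holds for every principally polarized abelian variety, by Banaszczyk's transference theorem [Ba].

### New results

**Theorem A.** *For all $g\ge2$ and $1\le k\le g$,*
$$\mathsf M_{g+1-k}(g)\ \asymp\ \Phi(g,k):=\left(\frac gk\cdot\frac{\log^2(2k)\,\log(2g)}{\log(2g/k)}\right)^{1/3}.$$

When $g/k$ is bounded, this is the combination of [BS] and [BPS]. Both inequalities are new as $g/k\to\infty$.

**Corollary.**

1. *$\mathsf M_g(g)\asymp g^{1/3}$. Every Jacobian has $g$ independent periods of squared length at most $Cg^{1/3}$, and this order is optimal in every genus.*
2. *If $j(g)/g\to1$, then $\mathsf M_{j(g)}(g)/\log g\to\infty$. So the theorem of [BPS] is sharp in the number of vectors.*
3. *If $0<\varepsilon\le\frac12$ and $g\ge\varepsilon^{-2}$, then $\mathsf M_{g+1-\lceil\varepsilon g\rceil}(g)\asymp(\varepsilon\log\frac1\varepsilon)^{-1/3}\log g$.*

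Parts 1 and 3 follow by substitution. For part 2, note that $\Phi\ge c\,n^{1/3}\log(2g)/\log(2n)$, where $n=g/k$.

The proof also settles the corresponding problem for lengths.

**Theorem B.** *For $1\le k\le g$, every closed orientable Riemannian surface of genus $g$ carries $g+1-k$ homologically independent loops of length at most*
$$47\,\log(2k)\,\sqrt{\operatorname{area}/k}.$$

Up to the constant, the cases $k=1$ and $k=g$ are inequalities of Gromov [G1, 1.2.D′], [G2, 2.C], and the case $k\asymp g$ is in [BPS]. The order is optimal for all $k$: attach $g-k$ long, very thin handles to a surface of genus $k$ with area $\asymp k$ and systole $\asymp\log(2k)$.

### Outline

Here is the heuristic behind the exponent $1/3$. Take a flat square torus of area about $g$, and attach about $g$ handles of modulus $T$ in the pattern of an expander. A form with a nonzero period around a handle costs energy at least $T$. A form dual to a loop of the torus, spread over a strip of width $w$, costs $\sqrt g/w$ in the strip and $w\sqrt g/T$ in the handles attached to it. The minimum over $w$ is about $\sqrt{g/T}$. The two costs balance at $T=g^{1/3}$.

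Earlier upper bounds use test forms supported in annuli. An annulus around a geodesic of hyperbolic length $\ell$ has capacity at least $\ell/\pi$. So on Buser's hairy torus (see [BPS]) such forms cannot give less than $c\sqrt g$. Our test forms instead leak into the thin parts of the surface, and we record the cost of this leakage by a measure.

Section 2 proves Theorem B. Sections 3–5 prove the upper bound in Theorem A, with Proposition 4.1 as the main step. Section 6 proves the lower bound.

## 2. A systolic inequality relative to a subspace

In Sections 2–4, $\Sigma$ is a closed oriented surface, possibly disconnected. Its genus $h$ is the sum of the genera of its components. Put $H(\Sigma)=H_1(\Sigma;\mathbb F_2)$, with the intersection form. For a subspace $V$, let $\operatorname{rk}V=\dim V/(V\cap V^\perp)$ be the rank of the form on $V$. Then
$$\operatorname{rk}V^\perp-\operatorname{rk}V=2(h-\dim V).\tag{1}$$

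Give $\Sigma$, or $\Sigma$ minus a finite set, a complete Riemannian metric. Let $\operatorname{sys}_V$ be the infimum of the lengths of loops whose class is not in $V$. Balls are closed. Every loop in a ball of radius less than $\operatorname{sys}_V/2$ lies in $V$, because joining its points to the centre writes it as a sum of loops shorter than $\operatorname{sys}_V$.

For a subset $X$, let $\delta(X)$ be the dimension of the subspace of $H(\Sigma)/V$ spanned by the loops in $X$. The next lemma uses a nerve graph, as in [BPS].

**Lemma 2.1.** *Let $0<L\le\operatorname{sys}_V$. If $X$ is covered by $N$ balls of radius $r\le L/7$, then $\delta(X)\le2N^{1+14r/L}$.*

*Proof.* Form a graph on the $N$ centres by joining any two at distance at most $3r$ with a shortest path. Cut a loop in $X$ into arcs of length at most $r$, and join the endpoints to nearby centres. The loop then differs from a cycle of the graph by a sum of loops of length at most $6r<L$. So the image of the mod 2 cycle space of the graph in $H(\Sigma)/V$ has dimension at least $\delta(X)$.

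If a nonzero cycle maps to zero, delete one of its edges. This does not change the image. Repeat until the map is injective. The remaining graph has at least $\delta(X)$ edges. Its girth is at least $L/(3r)>2j$, where $j=\lfloor L/(7r)\rfloor\ge L/(14r)$.

A graph on $N$ vertices with girth greater than $2j$ has at most $N^{1+1/j}+N$ edges (the Moore bound). Otherwise it has a subgraph of minimum degree greater than $N^{1/j}+1$, in which a ball of radius $j$ has more than $N$ vertices. ∎

**Proposition 2.2.** *Let $\Sigma$ be a closed Riemannian surface of area $\mathcal A$. If $\operatorname{rk}V^\perp\ge2k$ with $k\ge1$, then*
$$\operatorname{sys}_V\le47\log(2k)\sqrt{\mathcal A/k}.$$

*Proof.* Put $L=\operatorname{sys}_V$. For each class in $V^\perp$ choose a shortest mod 2 cycle representing it. Such a cycle is a disjoint union of simple closed geodesics. Let $X$ be the union of those components of these cycles whose classes are not in $V$. Then
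$$\delta(X)\ge\dim V^\perp/(V\cap V^\perp)\ge2k.$$

We claim that
$$\operatorname{area}B(x,r)\ge r^2\qquad(x\in X,\ r<L/2).\tag{2}$$
The argument adapts one of Guth [Gu]. Let $Z$ be a chosen cycle whose component through $x$ is not in $V$. On the component of $\Sigma$ containing $x$, take a smooth function $f$ with $|f-\operatorname{dist}(x,\cdot)|\le\epsilon$ and $|df|\le1+\epsilon$. Let $t\in(\epsilon,r-\epsilon)$ be a regular value of $f$ and of $f|_Z$, and put $D=\{f\le t\}$. Thus $B(x,t-\epsilon)\subset D\subset B(x,r)$.

All loops in $D$ lie in $V$. Hence the component of $Z$ through $x$ leaves $D$, and $Z\cap D$ has length at least $2(t-\epsilon)$. Also $Z$ has even intersection with every loop in $D$, since $[Z]\in V^\perp$. So $D\setminus Z$ can be coloured with two colours that alternate across $Z$. Adding the boundary of one colour to $Z$ replaces $Z\cap D$ by a subset of $\partial D$. By minimality, $\partial D$ has length at least $2(t-\epsilon)$. The coarea formula gives (2) as $\epsilon\to0$.

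Now take $r=L/(28\log 2k)$ and a maximal family of $N$ disjoint $r$-balls centred in $X$. By (2), $N\le\mathcal A/r^2$. The doubled balls cover $X$, and $2r\le L/7$. Lemma 2.1 gives $k\le N^{1+1/\log2k}$. If $N\le k$, the right side is at most $eN$. So $N\ge k/e$ in every case, and $L\le28\sqrt e\,\log(2k)\sqrt{\mathcal A/k}$. ∎

*Proof of Theorem B.* Let $L$ be the least number for which there are $g+1-k$ independent loops of length at most $L$. The loops shorter than $L$ generate a subgroup of $H_1(\Sigma;\mathbb Z)$ of rank at most $g-k$. Its image $V$ mod 2 satisfies $\dim V\le g-k$ and $\operatorname{sys}_V\ge L$. Apply (1) and Proposition 2.2. ∎

## 3. Weighted Riemann surfaces

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|t\|$ be the distance from $t\in\mathbb T$ to $0$. A Lipschitz map $u:\Sigma\to\mathbb T$ has a class $[u]\in H(\Sigma)$, defined by $[u]\cdot\gamma=\deg(u|_\gamma)\bmod2$ for all loops $\gamma$.

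A *weighted surface* $(\Sigma,\nu)$ is a closed Riemann surface with a finite, absolutely continuous measure. Its *size* is $h+\nu(\Sigma)$. Define
$$\mathcal E_\nu(u)=\int_\Sigma|du|^2+\int_\Sigma\|u\|^2\,d\nu .$$
The first term is the conformally invariant Dirichlet energy.

For $k\ge1$, call $(\Sigma,\nu)$ *$(k,M)$-deficient* if there is a subspace $V\subset H(\Sigma)$ such that
$$\dim V\le h-k,\qquad\text{and}\qquad \mathcal E_\nu(u)<M\ \Longrightarrow\ [u]\in V.$$
Harmonic forms minimize energy in their cohomology classes. Therefore
$$(S,0)\text{ is }(k,m_{g+1-k}(S))\text{-deficient}.\tag{3}$$

For the rest of this section, $(\Sigma,\nu)$ is $(k,M)$-deficient with subspace $V$, and has size at most $A$. In particular $A\ge h\ge1$. We discard components of genus zero, which preserves these assumptions.

**Lemma 3.1.** *There are a finite set $P\subset\Sigma$ and a complete smooth conformal metric $\rho$ on $\Sigma\setminus P$ with these properties.*

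*(a) The curvature lies in $[-C,C]$ and the injectivity radius is at least $c$.*

*(b) Every ball of radius 1 has $\nu$-measure at most $C$.*

*(c) The surface $\Sigma\setminus P$ consists of disjoint compact connected subsurfaces, called pieces, and flat tubes attached along their boundary circles. The pieces have total area at most $CA$. There are at most $CA$ tubes, each isometric to $[0,\ell]\times\mathbb T$ with $\ell\ge1$, or to $[0,\infty)\times\mathbb T$. Inside the pieces, the boundary circles have disjoint collars isometric to $[0,2]\times\mathbb T$.*

*Proof.* Give each component of $\Sigma$ a conformal metric $\rho_0$ that is hyperbolic, or flat of diameter 1. Call a $\rho_0$-ball *heavy* if its radius is at most 1 and its measure is at least 1.

Choose disjoint heavy balls $B(x_i,r_i)$ one after another, each with radius at most twice the infimum of the radii then available. The process stops after at most $\nu(\Sigma)$ steps. Any heavy ball of radius $r$ meets some $B(x_i,r_i)$ with $r_i\le2r$. It therefore contains a ball of radius $r_i/2$ centred in $B(x_i,2r_i)$.

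Let $P$ consist of an $(r_i/2)$-dense set of at most $C$ points in each $B(x_i,2r_i)$, together with one point in each component of $\Sigma$. Then $|P|\le CA$, and $P$ meets every heavy ball.

The complete hyperbolic metric on $\Sigma\setminus P$ has area at most $CA$. By the collar theorem [Bu, Ch. 4], the standard cusp neighbourhoods and the standard collars of the simple closed geodesics of length at most $1/4$ are disjoint, and there are at most $CA$ of them. Each is conformally a flat cylinder of circumference 1 and height at least 10 (see [BMMS, §2.2]).

Within height 1 of a finite end of such a cylinder, the logarithm of the hyperbolic conformal factor and its first two derivatives are uniformly bounded. Interpolate there to the flat metric, and use the flat metric further in. This defines $\rho$. The tubes are the parts at height at least 3 from the ends. Properties (a) and (c) follow.

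For (b), fix $x$. By construction there is a conformal embedding $\varphi$ of the unit disc $\mathbb D$ into $\Sigma\setminus P$ with $\varphi(0)=x$ and $\varphi(\frac1{16}\mathbb D)\supset B_\rho(x,c)$. Lift it to a univalent map $\tilde\varphi$ into the universal cover, $\mathbb D$ or $\mathbb C$, of the relevant component of $\Sigma$, with $\tilde\varphi(0)=0$. Put $s=|\tilde\varphi'(0)|$. In the hyperbolic case $s\le1$ by the Schwarz lemma. Koebe's growth and one-quarter theorems give
$$\tilde\varphi(\tfrac1{16}\mathbb D)\subset\{|z|\le s/8\}\subset\tilde\varphi(\mathbb D).$$
The middle disc projects onto a $\rho_0$-ball of radius at most 1 that misses $P$. That ball is not heavy, so $\nu(B_\rho(x,c))<1$. By (a), a unit ball is covered by at most $C$ balls of radius $c$. ∎

Until the end of Section 4, lengths and areas refer to $\rho$.

**Lemma 3.2.** *We have $\operatorname{sys}_V\ge c_1M$ for an absolute constant $c_1>0$.*

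*Proof.* Loops can be retracted out of the infinite tubes without being lengthened. So there is a shortest loop $\gamma$ not in $V$; let $\ell$ be its length. The distance between two of its points equals the length of the shorter arc between them. Otherwise $\gamma$ would be a sum of two shorter loops, one of them not in $V$. Thus $\gamma$ is a simple closed geodesic, and $\ell\ge c$.

For a small absolute $w>0$, the normal segments of length $w$ along $\gamma$ sweep out an embedded annulus. Indeed, if two of them met, their feet would be joined by an arc of $\gamma$ of length at most $2w$. This would give a small, possibly degenerate, geodesic triangle with two right angles, which (a) excludes.

As in [BS], let $u=\frac12+\frac s{2w}$ on the annulus, where $s$ is the signed distance to $\gamma$, and let $u=0$ elsewhere. Then $[u]=[\gamma]\notin V$. By (a) and (b), $M\le\mathcal E_\nu(u)\le C\ell$. ∎

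In particular, if $c_1M>1$, the core circle of every tube lies in $V$. Assume this, and let $K$ be a union of some pieces and of some finite tubes joining them. Let $\widehat K$ be $K$ with a disc attached to each boundary circle. Every class of $H(\widehat K)$ comes from a class of $K$, unique up to boundary circles. So there is a linear map
$$H(\widehat K)\longrightarrow H(\Sigma)/V .$$
Let $\widehat V$ be its kernel.

**Lemma 3.3.** *Suppose that every loop in every piece outside $K$ lies in $V$. Then $\operatorname{rk}\widehat V\le\operatorname{rk}V$ and $\operatorname{rk}\widehat V^\perp\ge\operatorname{rk}V^\perp$. Consequently $\dim\widehat V\le\operatorname{genus}(K)-k$.*

*Proof.* Cycles in $K$ have the same intersection numbers in $\widehat K$ as in $\Sigma$. This gives the first inequality.

A class $\alpha\in V^\perp$ has even intersection with the core of every tube, so it is represented by a cycle in the union of the pieces. Write $\alpha=\alpha_K+\alpha'$, where $\alpha_K$ is the part in $K$. Then $\alpha'\in V$. If $z$ is a cycle in $K$ with class in $V$, then $\alpha_K\cdot z=\alpha\cdot z=0$. Hence $\alpha_K\in\widehat V^\perp$. For $\alpha,\beta\in V^\perp$,
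$$\alpha_K\cdot\beta_K=\alpha\cdot\beta_K=\alpha\cdot\beta .$$
This gives the second inequality. The last assertion follows from (1). ∎

**Lemma 3.4.** *If $1\le\kappa\le\frac12\operatorname{rk}V^\perp$, in particular if $\kappa=k$, then*
$$M\le C\log(2\kappa)\sqrt{A/\kappa}.$$

*Proof.* Since $\kappa\le A$, we may assume $c_1M>1$. Let $K$ be the union of all the pieces, with no tubes. Attach a fixed smooth cap to each boundary circle. Then $\widehat K$ has area at most $CA$. Every loop in $\widehat K$ is homotopic to a loop in $K$ that is at most $C$ times as long. By Lemma 3.2, $\operatorname{sys}_{\widehat V}\ge cM$. Apply Lemma 3.3 and Proposition 2.2. ∎

## 4. Trading genus for weight

**Proposition 4.1.** *There are absolute constants $C_1,C_2,T_0$ with the following property. Let $(\Sigma,\nu)$ be $(k,M)$-deficient and of size at most $A$. Suppose that*
$$T\ge T_0,\qquad M\ge C_1T\Big(1+\frac{\log 2A}{\log T}\Big).\tag{4}$$
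*Then there is a $(k,M/C_2)$-deficient weighted surface $(\Sigma',\nu')$ with*
$$\operatorname{genus}(\Sigma')\le C_2AT^{-3/4},\qquad \nu'(\Sigma')\le2\nu(\Sigma)+C_2A/T.$$

*Proof.* Use the metric of Lemma 3.1. Call a piece *large* if its area is at least $T$, and *small* otherwise. There are at most $CA/T$ large pieces.

Let $W$ be a connected union of pieces and finite tubes. Intrinsic unit balls in $W$ have area at least $c$, so $W$ has diameter at most $C\operatorname{area}(W)$. An intrinsic ball of radius $T/2$ either is all of $W$ or contains a minimizing path of length $T/2$. If $\operatorname{area}(W)\ge T$, such a ball has area at least $cT$. Thus
$$\operatorname{area}(W)\ge T\ \Longrightarrow\ W\text{ is covered by at most }C\operatorname{area}(W)/T\text{ balls of radius }T.\tag{5}$$

Small pieces have diameter at most $CT$. For $C_1$ large, Lemma 3.2 shows that all their loops, and all cores of tubes, lie in $V$. By Lemma 3.3 there is at least one large piece.

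**Step 1. A bound for the genus of a subsurface.** Fix an absolute constant $C_0$ large enough for the covering estimates in Steps 2 and 3. It does not depend on $C_1$ or $T_0$. We claim that, for $C_1$ large, every compact subsurface $\Omega$ covered by $N\le C_0A$ balls of radius $C_0T$ satisfies
$$\operatorname{genus}(\Omega)\le2NT^{1/4}+CA/T.\tag{6}$$

By (4), $C_0T\le c_1M/7$ and $N^{14C_0T/(c_1M)}\le T^{1/4}$. Lemmas 2.1 and 3.2 give $\delta(\Omega)\le2NT^{1/4}$. By (1), Lemma 3.4 with $\kappa=\frac12\operatorname{rk}V^\perp\le A$, and (4),
$$\operatorname{rk}V\le\operatorname{rk}V^\perp\le\frac{CA\log^2(2A)}{M^2}\le\frac{CA\log^2T}{T^2}\le\frac{CA}T .$$
Let $U$ be the image of $H_1(\Omega;\mathbb F_2)$ in $H(\Sigma)$. The subspace $U\cap V$ has codimension $\delta(\Omega)$ in $U$. Hence
$$2\operatorname{genus}(\Omega)=\operatorname{rk}U\le\operatorname{rk}(U\cap V)+2\delta(\Omega)\le\operatorname{rk}V+2\delta(\Omega),$$
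which proves (6).

**Step 2. The part of the surface that we keep.** Let $G$ be the metric graph whose vertices are the pieces and whose edges are the finite tubes, with their lengths. For a subgraph $F$, let $|F|$ be the corresponding subsurface and $\ell(F)$ the total edge length.

Call $F$ *admissible* if it contains every large vertex and each of its components contains a large vertex. Let $\beta(F)$ be its first Betti number after all large vertices are identified. Then $\beta(F)\le CA$, and
$$\beta(F)\le\operatorname{genus}|F|+CA/T.\tag{7}$$

Put $R=\sqrt T$. Choose an admissible $F$ that maximizes $\beta(F)-\ell(F)/R$, and let $K=|F|$. Comparison with the subgraph consisting of the large vertices alone gives $\ell(F)\le R\beta(F)$. By (5), $K$ is covered by
$$N\le C\,\frac{A+R\beta(F)}T$$
balls of radius $T$. Now (6) and (7) give
$$\beta(F)\le CAT^{-3/4}+CT^{-1/4}\beta(F).$$
For $T_0$ large we can absorb the last term. Thus $\beta(F)\le CAT^{-3/4}$, and
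$$N\le CA/T,\qquad\operatorname{genus}(K)\le CAT^{-3/4}.\tag{8}$$

Let $G/F$ be the graph obtained by collapsing all of $F$ to one root vertex. The choice of $F$ implies:

$(\ast)$ *Every connected subgraph of $G/F$ that contains the root and a cycle has length at least $R$.*

Otherwise, adding that subgraph to $F$ would increase $\beta-\ell/R$.

**Step 3. A cutoff function.** We construct a compactly supported Lipschitz function $\phi:\Sigma\setminus P\to[0,1]$ such that:

- (i) $\phi=1$ on $K$;
- (ii) $\int|d\phi|^2\le CA/T$;
- (iii) each component of $\{\phi>0\}\setminus K$ is adjacent to at most one boundary circle of $K$.

Start with $\chi=\max(0,\,1-\operatorname{dist}(\cdot,K)/T)$. The set where $0<\chi<1$ meets each tube in area at most $2T$. Its total area is therefore at most $CAT$, and $\int|d\chi|^2\le CA/T$. We modify $\chi$ to obtain (iii).

Form $F^+$ from $F$ by adding all pieces at distance at most $T$ from $K$, and then all tubes of length at most $2T$ with both ends on vertices now present. A path of length at most $T$ from $K$ to a piece crosses only pieces and tubes of $F^+$. So $F^+$ is admissible and $F^+/F$ is connected.

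The added pieces are small, so $|F^+|$ lies within distance $CT$ of $K$. It is covered by $N$ balls of radius $C_0T$. By (6), (7) and (8), the first Betti number $q$ of $F^+/F$ satisfies
$$q\le\beta(F^+)\le CAT^{-3/4}.$$

Choose a spanning tree of shortest paths from the root of $F^+/F$, and let $p$ denote distance from the root in this tree. Each of the $q$ edges $e=vv'$ outside the tree satisfies
$$p(v)+p(v')+\ell(e)\ge R,\qquad |p(v)-p(v')|\le\ell(e).$$
The first inequality follows from $(\ast)$. We can therefore cut $e$ at an interior point so that both new leaves have depth at least $R/4$. Doing this for all $q$ edges gives a metric tree with $2q$ new leaves. Extend $p$ to this tree.

On the paths from the root to the new leaves, put $\psi=\max(0,\,1-4p/R)$. In particular $\psi=1$ at the root, also when $q=0$. Extend $\psi$ to be constant on each subtree hanging off these paths. Then $\psi$ vanishes at the cut points, and
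$$\int|\psi'|^2\le2q\cdot\frac4R\le CA/T .$$

Regard $\psi$ as a function on $|F^+|$ that equals 1 on $K$, is constant on each piece, and depends only on height in each tube. It has the same energy, since the tubes have circumference 1.

Next extend $\psi$ to the rest of the surface. If a tube outside $F^+$ has both ends on $|F^+|$, its length exceeds $2T$; extend $\psi$ constantly over each half. If a tube has only one end on $|F^+|$, extend $\psi$ constantly over the whole tube. Put $\psi=0$ elsewhere. All jumps of $\psi$ occur where $\chi=0$.

Hence $\phi=\min(\chi,\psi)$ is Lipschitz and satisfies (i) and (ii). It vanishes on the circles over the cut points, and on a circle in each tube outside $F^+$. A path in $\{\phi>0\}\setminus K$ between two different boundary circles of $K$ would therefore join two different branches of the tree without passing through the root. This proves (iii).

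**Step 4. The new weighted surface.** Number the boundary circles of $K$ by $i$. Let $Q_i=[0,2]\times\mathbb T\subset K$ be the collar of the $i$-th circle, which we place at $\{2\}\times\mathbb T$. Let $U_i$ be the component of $\{\phi>0\}\setminus K$ adjacent to this circle. By (iii), the sets $U_i$ are disjoint.

Let $\Sigma'=\widehat K$, made into a Riemann surface by prolonging each collar to an infinite cylinder and adding a point. Put
$$w_i=\int_{U_i}|d\phi|^2+\nu(U_i)+\nu(Q_i).$$
Let $\nu_i$ be $w_i$ times Lebesgue measure on $[0,1]\times\mathbb T\subset Q_i$, and set
$$\nu'=\nu|_K+\sum_i\nu_i .$$
By (8) and (ii), the genus and the mass satisfy the stated bounds. By Lemma 3.3, $\dim\widehat V\le\operatorname{genus}(\Sigma')-k$.

It remains to show that $[u']\in\widehat V$ whenever $u':\Sigma'\to\mathbb T$ has $\mathcal E_{\nu'}(u')<M/C_2$. We transplant $u'$ to $\Sigma$.

In $Q_i$, put $e_i(s)=\int_{\mathbb T}|\partial_\theta u'(s,\theta)|^2d\theta$. By averaging, there is a point $(s_i,\theta_i)\in[0,1]\times\mathbb T$ with
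$$w_i\|u'(s_i,\theta_i)\|^2+e_i(s_i)\le\int\|u'\|^2d\nu_i+\int_{Q_i}|du'|^2.\tag{9}$$
The circle $\{s_i\}\times\mathbb T$ bounds a disc in $\Sigma'$, so $u'$ has a real lift $f_i$ on it. Choose the lift so that $t_i=f_i(\theta_i)$ satisfies $|t_i|=\|u'(s_i,\theta_i)\|$. By Cauchy–Schwarz, $|f_i-t_i|^2\le e_i(s_i)$.

Define a Lipschitz map $u:\Sigma\to\mathbb T$ as follows, reading real values mod 1.

- On $[s_i,2]\times\mathbb T\subset Q_i$, interpolate linearly from $f_i$ to the constant $t_i$.
- On the rest of $K$, put $u=u'$.
- On $U_i$, put $u=t_i\phi$.
- Elsewhere, put $u=0$.

The interpolation contributes at most $3e_i(s_i)+2\nu(Q_i)(t_i^2+e_i(s_i))$ to $\mathcal E_\nu(u)$. The set $U_i$ contributes at most $t_i^2\big(\int_{U_i}|d\phi|^2+\nu(U_i)\big)$. By Lemma 3.1(b), $\nu(Q_i)\le C$. So the two contributions total at most $2w_it_i^2+Ce_i(s_i)$. Summing (9) gives
$$\mathcal E_\nu(u)\le C\,\mathcal E_{\nu'}(u').$$
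For $C_2$ large, it follows that $[u]\in V$.

Finally, let $z$ be a cycle in $K$ representing $[u']$, and let $I\subset V$ be the span of the boundary circles of $K$. On $K$ the maps $u$ and $u'$ are homotopic. On $\Sigma\setminus K$ the map $u$ has a real lift. So $[u]-[z]$ has zero intersection with every cycle disjoint from $\partial K$. The classes of these cycles form $I^\perp$, whence $[u]-[z]\in I$. Thus $[z]\in V$, which means $[u']\in\widehat V$. ∎

## 5. The upper bound in Theorem A

Write $\Phi=\Phi(g,k)$, and put
$$n=\frac gk,\quad a=\log2n,\quad b=\log2k,\quad J=\frac{\log2g}{a}\ge1,\quad T=n^{1/3}\Big(\frac{ab}{\log2g}\Big)^{2/3}.$$
Then
$$\Phi=TJ=b\sqrt{n/T}.\tag{10}$$
Since $\max(a,b)\le\log2g\le a+b$, we also have
$$cn^{1/3}\le T\le n^{1/3}a^{2/3}.\tag{11}$$

Let $S$ have genus $g$, put $M=m_{g+1-k}(S)$, and fix a large absolute constant $n_0$.

If $n\le n_0$, then $T\asymp1$. By (3) and Lemma 3.4, $M\le Cb\sqrt n\le C\Phi$.

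If $n>n_0$, then $T\ge T_0$ and $\log T\asymp a$. For every $A\le2C_2g$, the lower bound required of $M$ in (4) is then at most $CTJ=C\Phi$. So either $M\le C\Phi$, and we are done, or we can apply Proposition 4.1 twice, starting from $(S,0)$.

The first application gives size at most $CgT^{-3/4}$ and mass at most $Cg/T$. The second gives genus at most $CgT^{-3/2}$ and mass at most $Cg/T$. The result is $(k,M/C_2^2)$-deficient and has size at most $Cg/T$. By Lemma 3.4 and (10),
$$M\le Cb\sqrt{n/T}=C\Phi .\qquad∎$$

## 6. The lower bound in Theorem A

We use four known results.

**(A)** $\mathsf M_1(g)\ge c\log g$ for every $g\ge2$ [BS].

**(B)** For every $k\ge2$ there is a closed hyperbolic surface of genus $k$ with systole at least $c\log2k$. This is due to Liu and Petri [LP]; see also [KS, Theorem 1.1].

**(C)** For every large prime $q\equiv1\pmod4$ there is a connected 6-regular graph with $N=q(q^2-1)$ or $N=q(q^2-1)/2$ vertices, girth at least $c\log N$, and first nonzero Laplace eigenvalue at least $6-2\sqrt5$ [LPS].

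**(D)** If two Riemann surfaces are joined by a separating neck that shrinks to a node, the Gram period matrix converges to the direct sum of their Gram period matrices [Fay, Ch. III]. See also [BMMS, Theorem 1.2].

Apply (D) with a torus whose Gram matrix is $\operatorname{diag}(\epsilon,1/\epsilon)$, for small $\epsilon$. Successive minima are continuous in the Gram matrix, so
$$\mathsf M_{j+1}(g+1)\ge\mathsf M_j(g).\tag{12}$$

We also need a switching lemma, proved by the method of Erdős and Sachs [ES].

**Lemma 6.1.** *Let $X$ and $B$ be simple graphs, each with $N$ vertices and all degrees less than $\Delta$, where $\Delta\ge2$. For a bijection $\sigma$ between their vertex sets, form $\Gamma_\sigma$ from $X\sqcup B$ by adding the matching edges $v\,\sigma(v)$. For some $\sigma$, every cycle of $\Gamma_\sigma$ through a matching edge has length at least $\frac{\log N}{2\log\Delta}$.*

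*Proof.* Choose $\sigma$ to maximize the least length $j$ of such a cycle. Subject to that, minimize the number of such cycles of length $j$. We may assume $j$ is finite. As $j\ge2$, it suffices to prove $\Delta^{j+2}\ge N$.

Let $vx$ be a matching edge on a cycle of length $j$. At most $\Delta^{j+2}$ vertices are within distance $j$ of it. If $\Delta^{j+2}<N$, some matching edge $v'x'$ is at distance greater than $j$ from it. Here $v,v'\in X$. Replace these two edges by $vx'$ and $v'x$.

Take a cycle that uses a new edge, and remove the new edges from it. If a remaining path joins $\{v,x\}$ to $\{v',x'\}$, the cycle is longer than $j$. Otherwise there remain a path from $v$ to $x$ and a path from $v'$ to $x'$. Each has length at least $j-1$, so the cycle has length at least $2j$.

The switch therefore destroys a cycle of length $j$ and creates none of length at most $j$. This contradicts the choice of $\sigma$. ∎

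Keep the notation of Section 5. If $n\le n_0$, then $\Phi\asymp\log g$ and (A) suffices. Assume from now on that $n>n_0$, with $n_0$ large.

### The surface

By (C) and the prime number theorem for progressions, choose a graph $X$ as in (C) with $cg\le N\le g/6$. Let $Y$ be a surface of genus $k$ as in (B), or the unit square torus if $k=1$.

Mark $N$ points on $Y$ successively, each as far as possible from the earlier ones. For some $r$, the marked points are $r$-separated and $r$-dense. Comparing areas gives $r\asymp n^{-1/2}$. Rescale $Y$ so that $r=10$. Then
$$\operatorname{sys}(Y)\ge cb\sqrt n,\qquad -C/n\le\text{curvature}\le0.\tag{13}$$
The balls $B_x=B(x,10)$ about the marked points are embedded discs, uniformly close to Euclidean discs. They cover $Y$ with multiplicity at most $C$.

Let $B$ be the graph joining marked points at distance at most $T^{3/2}+20$. By (11), $T^{3/2}\le a\sqrt n$. Comparing areas shows that the degrees of $B$ are at most $Cne^{Ca}\le(2n)^C$. Identify the vertices of $X$ with the marked points by a bijection $\sigma$ from Lemma 6.1, with $\Delta=(2n)^C$. Together with the girth of $X$, this gives:

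$(\ast\ast)$ *Every cycle of $\Gamma_\sigma$ that contains an edge of $X$ has length at least $cJ$.*

Around each marked point remove six discs of radius $1/10$, centred at the vertices of a regular hexagon of radius $1/2$. Call the remaining surface $Y^\circ$. For each edge $xy$ of $X$, join a hole at $x$ to a hole at $y$ by a flat tube $[0,T]\times\mathbb T$. Use each hole once, and glue at constant speed, compatibly with orientations.

The result is a Riemann surface $S$ of genus $g'=k+3N\le g$. Let $\Lambda_0\subset\Lambda(S)$ be generated by the forms Poincaré dual to the cores of the tubes. Its rank is at most $3N=g'-k$.

**Proposition 6.2.** *Every $\omega\in\Lambda(S)\setminus\Lambda_0$ has $E(\omega)\ge c\Phi$.*

This gives $m_{g'+1-k}(S)\ge c\Phi$. By (12), $\mathsf M_{g+1-k}(g)\ge c\Phi$, which completes the proof of Theorem A.

*Proof.* Write $E=E(\omega)$ and $\omega=du$ with $u:S\to\mathbb T$.

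**Step 1. The map $u$ is nearly constant on most of $Y^\circ$.** Put $f=e^{2\pi iu}$, so that $\int_S|df|^2=4\pi^2E$. The holes have uniform size and separation. So $f|_{Y^\circ}$ has an extension $\tilde f$ to $Y$ with $\int_Y|d\tilde f|^2\le CE$.

Let $f_x$ be the mean of $\tilde f$ on $B_x$. Let $\bar f$ be the mean of $f$ on any of the six boundary circles at $x$. The Poincaré and trace inequalities give
$$\int_{B_x}|\tilde f-f_x|^2+|\bar f-f_x|^2\le C\int_{B_x}|d\tilde f|^2 .$$
By Cauchy–Schwarz, the squared difference between the means of $f$ on the two ends of a tube is at most $T$ times the energy of $f$ in that tube. Therefore
$$\sum_{xy\text{ edge of }X}|f_x-f_y|^2\le CTE .$$
The spectral gap of $X$ gives $z\in\mathbb C$ with $\sum_x|f_x-z|^2\le CTE$. Hence
$$\int_{Y^\circ}|f-z|^2\le CTE.\tag{14}$$

**Step 2. A short level set.** There is an arc $I\subset\mathbb T$ of length $1/2$ on which $|e^{2\pi it}-z|\ge1$. By (14), $Y^\circ\cap u^{-1}(I)$ has area at most $CTE$. As in the Modica–Mortola estimate for phase transitions, the coarea formula and Cauchy–Schwarz give
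$$\int_I\operatorname{length}\big(Y^\circ\cap u^{-1}(t)\big)\,dt=\int_{Y^\circ\cap u^{-1}(I)}|du|\le C\sqrt T\,E .$$
So some regular level set $Z=u^{-1}(t)$, transverse to $\partial Y^\circ$, has length at most $C\sqrt T\,E$ in $Y^\circ$. It is an oriented cycle Poincaré dual to $\omega$.

Orient the edges of $X$. Let $w_e\in\mathbb Z$ be the algebraic number of times $Z$ crosses the tube $e$. Up to sign, $w_e$ is the period of $\omega$ around that tube. The energy in the tube is thus at least $Tw_e^2$, and
$$W:=\sum_e|w_e|\le E/T.\tag{15}$$

Let $\pi:Y\to Y$ collapse the ball $B(x,1)$ about each marked point to $x$. Let it stretch $B(x,2)\setminus B(x,1)$ radially over $B(x,2)$, and be the identity elsewhere. This map is $C$-Lipschitz and homotopic to the identity. The chain $\zeta=\pi(Z\cap Y^\circ)$ satisfies
$$\operatorname{length}(\zeta)\le C\sqrt T\,E,\qquad\partial\zeta=-\sum_ew_e\,\partial e.\tag{16}$$
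Concatenating its arcs wherever possible, we write $\zeta$ as a sum of closed curves and at most $W$ paths between marked points.

**Step 3. The case $W=0$.** Here $Z$ crosses each boundary circle of $Y^\circ$ algebraically zero times. Close up $Z\cap Y^\circ$ by arcs in these circles to get a cycle $Z'$ in $Y^\circ$. In $S$, the classes of $Z$ and $Z'$ differ by a combination of cores. Also $\pi(Z')=\zeta$.

If $\zeta$ were null-homologous in $Y$, then $Z'$ would be homologous in $Y^\circ$ to a combination of boundary circles. That would give $\omega\in\Lambda_0$. So some closed curve of $\zeta$ is not contractible. By (13) and (16), $\sqrt T\,E\ge cb\sqrt n$. By (10), $E\ge c\Phi$.

**Step 4. The case $W\ge1$.** Cut each of the paths in $\zeta$ into as few subpaths of length at most $T^{3/2}$ as possible. Move each division point to a marked point within distance 10. This replaces the paths by walks in $B$ with the same endpoints. By (15) and (16), the total number of steps is at most
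$$W+\frac{C\sqrt T\,E}{T^{3/2}}\le\frac{CE}T .$$

Add these walks to the chain $\sum w_ee$ in $X$. By (16), suitable multiples of at most $2W$ matching edges complete the sum to an integral 1-cycle in $\Gamma_\sigma$. Its support has at most $CE/T$ edges and contains an edge of $X$.

Every edge in the support of a 1-cycle lies on a simple cycle within that support. By $(\ast\ast)$, $CE/T\ge cJ$. By (10), $E\ge cTJ=c\Phi$. ∎
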